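\documentclass[10pt]{article}
\usepackage{a4,amsthm,amsmath,amssymb}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{Holomorphic one-forms force\\ hitting measures to be singular}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the singularity conjecture of Kaimanovich and Le Prince for every cocompact lattice of $\PU(n,1)$ with virtually positive first Betti number: the hitting measure of a finitely supported random walk is singular with respect to Lebesgue measure. This includes all cocompact arithmetic lattices of the first kind, in every dimension. If the lattice itself has positive first Betti number, one exponential moment of explicit order can replace finite support, and exponential moments of small order cannot. A matrix contraction argument shows that a density would be H\"older continuous. Testing it against exponentials of abelian integrals then gives a contradiction.
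\end{abstract}

\tableofcontents

\section{Introduction}

A random walk on a lattice $\Gamma$ of $\PU(n,1)$, viewed in the unit ball of $\C^n$, converges to a random point of the unit sphere. We ask whether the law of this point, the \emph{hitting measure}, can have a density when the walk has only finitely many possible steps.

The question goes back to the discretization of Brownian motion. Furstenberg \cite{Fu} constructed, on any lattice, a random walk whose hitting measure is Lebesgue measure. Its steps are unbounded, and one would like to know whether this is unavoidable and how light their tails can be.

It also appears in the theory of random matrix products. Kaimanovich and Le Prince \cite{KLP} conjectured that a finitely supported law always has a singular stationary measure. There are counterexamples if the group is allowed to be non-discrete \cite{BPS,Bou}. The statement for discrete subgroups of semisimple Lie groups is known as the \emph{singularity conjecture}.

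In rank one the conjecture has been reduced to cocompact lattices \cite{GLJ,KZ1,KZ2}. It was recently proved for cocompact Fuchsian groups by B\'enard \cite{Be} and by Kosenko and Tiozzo \cite{KT}, and for a class of real hyperbolic lattices containing all cocompact Kleinian groups by Bogachev \cite{Bog}. To our knowledge it was not known for any cocompact lattice of $\PU(n,1)$ with $n\geq2$. We prove it whenever a finite cover of the ball quotient carries a non-zero holomorphic one-form.

Our regularity step is in the spirit of the method by which Chazottes and Ugalde \cite{CU} show that certain projections of Markov measures are Gibbsian. They express a ratio of probabilities through a long product of non-square matrices, and deduce its H\"older continuity from the projective contraction of the product. Here the matrices are exit laws of the walk, and contraction turns an integrable density into a H\"older one. This gain allows us to integrate certain unbounded holomorphic functions on which $\Gamma$ acts by characters.

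\head{Description of the paper.}
Section \ref{setup} fixes the notation and expresses the hypothetical density as a limit of ratios. Section \ref{result} contains the main theorem, and Section \ref{proof} its proof. Section \ref{examples} gives lattices to which it applies and shows that the moment assumption cannot be dropped. Related work and the remaining cases are discussed in Section \ref{open}. Four lemmas are proved in Section \ref{lemmas}.

\section{Set-up and ansatz for the density}\label{setup}

\subsection{Set-up}

Let $\B$ be the unit ball of $\C^n$ for the Euclidean norm $\|\cdot\|$, let $S=\partial\B$, and let $m$ be normalized Lebesgue measure on $S$. The group $\PU(n,1)$ acts on $\B$ by biholomorphisms. We normalize the invariant distance by $\tanh d(0,z)=\|z\|$ and write
\[
|z|:=d(0,z),\qquad Q:=2n .
\]
Throughout, $\Gamma$ is a cocompact lattice in $\PU(n,1)$. In metric expressions an element $x\in\Gamma$ stands for the point $x0$. A ball of radius $r$ contains at most $Ce^{Qr}$ elements of $\Gamma$.

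The Gromov product $(x|y)_w=\frac12\big(d(x,w)+d(y,w)-d(x,y)\big)$ extends continuously to $x,y\in\B\cup S$. The subscript is omitted when $w=0$. There is $\delta>0$ such that
\begin{equation}\label{hyp}
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta ,
\end{equation}
and the definition gives
\begin{equation}\label{base}
(x|y)_w=|w|+(x|y)-(x|w)-(w|y).
\end{equation}
On $S$ one has $e^{-2(\eta|\eta')}=\frac12|1-\langle\eta,\eta'\rangle|\leq\|\eta-\eta'\|$. For $s\ge0$ the sets $\{\eta':(\eta|\eta')>s\}$ have measure comparable to $e^{-Qs}$, and Lebesgue's differentiation theorem holds for them \cite[Ch.~5]{Ru}.

The density of $xm$ is the Poisson kernel $P(x,\cdot)$, where
$P(z,\eta)=(1-\|z\|^2)^n|1-\langle z,\eta\rangle|^{-2n}$. It satisfies
\begin{equation}\label{poisson}
\frac{P(y,\eta)}{P(x,\eta)}=e^{Q(d(x,y)-2(x|\eta)_y)},
\qquad P(x,\eta)=e^{Q(2(x|\eta)-|x|)} .
\end{equation}

\head{The random walk.}
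Let $\mu$ be a probability measure on $\Gamma$. We always assume that it is \emph{non-degenerate}: its support generates $\Gamma$ as a semigroup. The walk $(X_j)$ moves from $x$ to $x\gamma$ with probability $\mu(\gamma)$. Started at the identity $e$, it converges almost surely to a point $X_\infty\in S$. The law $\nu$ of $X_\infty$ has no atoms, and it is the only probability measure on $S$ with $\nu=\sum_\gamma\mu(\gamma)\gamma\nu$; see \cite{Ka}.

Let $G(x,y)$ be the expected number of visits to $y$ starting from $x$, and let $F(x,y)=G(x,y)/G(e,e)>0$ be the probability of at least one visit. A function $h$ on $\Gamma$ is \emph{harmonic} if $h(x)=\sum_\gamma\mu(\gamma)h(x\gamma)$. Non-negative harmonic functions satisfy
\begin{equation}\label{harnack}
h(x)\geq F(x,y)\,h(y).
\end{equation}

\subsection{Ansatz for the density}

Suppose that $\nu$ is not singular with respect to $m$. Its absolutely continuous part is stationary, so uniqueness gives $\nu=fm$ with $f\in L^1(m)$. The density of $x\nu$ at $\eta$ is
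\[
h_\eta(x):=P(x,\eta)\,f(x^{-1}\eta),
\]
and $h_\eta$ is harmonic for almost every $\eta$. The next lemma magnifies $f$ around one of its Lebesgue points.

\begin{lemma}\label{blowup}
Assume that $\nu=fm$ and $\sum_\gamma\mu(\gamma)|\gamma|<\infty$. There are numbers $a,\varepsilon>0$ and a sequence $y_k\in\Gamma$, converging to a point $\xi\in S$, such that
\[
F(y_k,e)\geq\varepsilon e^{-Q|y_k|}
\qquad\text{and}\qquad
f(y_k^{-1}\eta)\to a\quad\text{for $m$-almost every }\eta .
\]
\end{lemma}

The proof is in Section \ref{lemmas}. By the lemma and \eqref{harnack}, $h_\eta$ is strictly positive for almost every $\eta$. By \eqref{poisson}, for $\eta,\eta'$ outside a null set,
\begin{equation}\label{ansatz}
\frac{f(\eta)\,e^{-2Q(\xi|\eta)}}{f(\eta')\,e^{-2Q(\xi|\eta')}}
=\lim_{k\to\infty}\frac{h_\eta(e)/h_{\eta'}(e)}{h_\eta(y_k)/h_{\eta'}(y_k)} .
\end{equation}
So $f$ will be regular if, for $\eta'$ close to $\eta$, the positive vectors $h_\eta$ and $h_{\eta'}$ are nearly proportional on a large part of $\Gamma$. This is a statement about their projective distance.

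\section{Main result: when the hitting measure is singular}\label{result}

Let $\Omega(\Gamma)$ be the space of $\Gamma$-invariant holomorphic one-forms on $\B$, and let $\|\omega\|_\infty$ be the supremum of $|\omega(v)|$ over unit tangent vectors $v$. We use Hodge theory in the following form. Every $\omega\in\Omega(\Gamma)$ is closed, so it has a holomorphic primitive $\Phi_\omega$ with $\Phi_\omega(0)=0$, and
\begin{equation}\label{period}
\Phi_\omega(\gamma z)=\Phi_\omega(z)+\pi_\omega(\gamma),
\qquad |\Phi_\omega(z)|\leq\|\omega\|_\infty\,d(0,z),
\end{equation}
where $\pi_\omega:\Gamma\to\C$ is a homomorphism. Moreover
\begin{equation}\label{hodge}
\Omega(\Gamma)\to\operatorname{Hom}(\Gamma,\R),\quad
\omega\mapsto\Ima\pi_\omega,\quad\text{is a real-linear isomorphism.}
\end{equation}
If $\Gamma$ is torsion-free, this is the Hodge decomposition of $H^1$ on the compact K\"ahler manifold $\Gamma\backslash\B$. In general one applies it to a torsion-free normal subgroup of finite index and takes invariants. We write $b_1(\Gamma)$ for the dimension of $\operatorname{Hom}(\Gamma,\R)$.

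\begin{definition}[Integral form]
A non-zero $\omega\in\Omega(\Gamma)$ is integral if $\Ima\pi_\omega$ takes its values in $2\pi\Z$.
\end{definition}

When $b_1(\Gamma)>0$, integral forms exist by \eqref{hodge}, and we set
\[
p(\Gamma):=\max\Big\{2n,\ \min_{\omega\ \mathrm{integral}}\|\omega\|_\infty\Big\}.
\]

\begin{main}
Let $n\geq1$ and let $\Gamma$ be a cocompact lattice in $\PU(n,1)$. There is a constant $K(\Gamma)$ such that the hitting measure of a non-degenerate probability measure $\mu$ on $\Gamma$ is singular with respect to $m$ under either of the following hypotheses.
\begin{itemize}
\item[{\bf (H1)}] Some subgroup $\Gamma'$ of finite index has $b_1(\Gamma')>0$, and
$\sum_\gamma\mu(\gamma)e^{K(\Gamma)|\gamma|^2}<\infty$.
\item[{\bf (H2)}] $b_1(\Gamma)>0$, and $\sum_\gamma\mu(\gamma)e^{p|\gamma|}<\infty$ for some $p>p(\Gamma)$.
\end{itemize}
\end{main}

Both moment conditions hold when $\mu$ is finitely supported. No symmetry of $\mu$ is assumed. As far as we know, the statement under (H2) is new even for closed surface groups.

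Kim and Zimmer have proved the singularity conjecture in rank one for non-uniform lattices \cite{KZ1} and for Zariski dense discrete subgroups of infinite covolume \cite{KZ2}. Together with their results, the theorem gives the following.

\begin{corollary}
Let $\Gamma<\PU(n,1)$ be any Zariski dense discrete subgroup. If some finitely supported non-degenerate walk on $\Gamma$ has a non-singular hitting measure, then $\Gamma$ is a cocompact lattice and all its subgroups of finite index have finite abelianization.
\end{corollary}

\begin{remark}
We do not prove the conjecture for lattices with this last property. We know of no lattice in $\PU(n,1)$ that has been shown to have it, but there are candidates; see Section \ref{open}.
\end{remark}

\section{Proof of the main theorem}\label{proof}

The first three subsections prove the following regularity statement, which involves no Betti number. The fourth uses it to reach a contradiction.

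\begin{theorem}\label{holder}
Assume that $\sum_\gamma\mu(\gamma)e^{p|\gamma|}<\infty$ for some $p>Q$, and that $\nu$ is not singular. Then $\nu$ has a strictly positive H\"older continuous density.
\end{theorem}

We work under these assumptions and fix $\kappa$ with $0<\kappa<\min\{Q,p-Q\}$. Constants $C$ may depend on $\Gamma$ and $\mu$. Points $\eta,\eta'$ are taken in a $\Gamma$-invariant set of full measure on which all the almost sure statements used below hold.

Let $y_k,\xi,a,\varepsilon$ be given by Lemma \ref{blowup}. Choose $\gamma_0\in\Gamma$ with $\gamma_0\xi\neq\xi$. Let $U$ be the complement of a closed neighbourhood of $\xi$ so small that $U\cup\gamma_0U=S$. After discarding finitely many $k$, there is $D_0$ with
\begin{equation}\label{D0}
(y_k|\eta)\leq D_0\qquad\text{for all $k$ and all }\eta\in U.
\end{equation}

\subsection{Two-sided bounds for the density}

By \eqref{harnack} and \eqref{poisson}, for $\eta\in U$,
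\[
f(\eta)\leq\frac{h_\eta(y_k)}{F(y_k,e)}
\leq\varepsilon^{-1}e^{2QD_0}f(y_k^{-1}\eta).
\]
Letting $k\to\infty$ shows that $f$ is bounded on $U$. By \eqref{harnack}, the ratio $f(\gamma_0^{-1}\eta)/f(\eta)$ lies between two positive constants. Hence $f$ is bounded on $S$.

Consider the shadow $O_D(x):=\{\eta:(0|\eta)_x\leq D\}$. The complement of $x^{-1}O_D(x)$ is $\{\zeta:(x^{-1}|\zeta)>D\}$, whose diameter tends to zero uniformly in $x$ as $D\to\infty$. As $\nu$ has no atoms, for large $D$ we have
\begin{equation}\label{shadow}
x\nu(O_D(x))\geq 3/4\qquad\text{for all }x\in\Gamma .
\end{equation}
On $O_D(x)$ one has $P(x,\cdot)\geq e^{Q(|x|-2D)}$, so $m(O_D(x))\leq Ce^{-Q|x|}$. Integrating $f(\eta)\geq F(e,x)h_\eta(x)$ over $O_D(x)$ and translating, we get
\begin{equation}\label{green}
G(x,y)\leq Ce^{-Qd(x,y)} .
\end{equation}

Let $\PP^\eta_x$ be the law of the chain started at $x$ with transition probabilities $\mu(y^{-1}y')h_\eta(y')/h_\eta(y)$. This is the law of the walk conditioned on $X_\infty=\eta$, so the chain converges to $\eta$ almost surely. The next lemma says that it passes near each point of the ray from $x$ to $\eta$, and rarely makes a long jump near a given point. Its proof (Section \ref{lemmas}) uses the upper bound on $f$ and \eqref{green}.

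\begin{lemma}\label{chain}
Let $x\in\Gamma$, $w\in\B$ and $R,l\geq0$.
\begin{itemize}
\item[(a)] If $(x|\eta)_w\leq D$, then
\[
\PP^\eta_x\big(d(X_j,w)>R\text{ for all }j\big)\leq C_D\,e^{-\kappa R}/f(x^{-1}\eta).
\]
\item[(b)] For every $w$,
\[
\PP^\eta_x\big(d(X_j,X_{j+1})\geq d(X_j,w)+l\text{ for some }j\big)\leq C\,e^{-\kappa l}/f(x^{-1}\eta).
\]
\end{itemize}
\end{lemma}

Apply (a) with $x=y_k$, $w=0$ and $\eta\in U$, choosing $R$ so that $C_{D_0}e^{-\kappa R}\leq a/4$. For large $k$ the chain visits $\{|y|\le R\}$ with probability at least $1/2$. Therefore
\[
\frac12\leq\sum_{|y|\leq R}\frac{G(y_k,y)\,h_\eta(y)}{h_\eta(y_k)}
\leq C_R\,\frac{f(\eta)}{f(y_k^{-1}\eta)} ,
\]
by \eqref{green}, \eqref{harnack} and $P(y_k,\eta)\geq e^{-Q|y_k|}$. Letting $k\to\infty$ bounds $f$ from below on $U$, and then on $\gamma_0U$. Thus
\begin{equation}\label{twosided}
C^{-1}\leq f\leq C\qquad\text{almost everywhere.}
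\end{equation}
From now on the denominators in Lemma \ref{chain} are absorbed in the constants.

\subsection{Contractivity of the exit matrices}

Fix $\eta\neq\eta'$ and put
\[
T:=(\eta|\eta'),\qquad t(y):=(y|\eta),\qquad E_s:=\{y\in\Gamma:t(y)\leq s\}\quad(s\geq0).
\]
As in \cite[\S4.1]{CU}, we use one positive vector to make the matrices stochastic, and follow the quotient of another vector by it. The first vector is $h:=h_\eta+h_{\eta'}$, and the quotient is $u:=h_\eta/h$, with values in $(0,1)$. Write $\osc(s):=\sup_{E_s}u-\inf_{E_s}u$.

\begin{proposition}\label{contraction}
There are $\alpha,C>0$, independent of $\eta$ and $\eta'$, such that
$\osc(s)\leq Ce^{-\alpha(T-s)}$ for all $s\geq0$.
\end{proposition}

\begin{proof}
The chain with transition probabilities $\mu(y^{-1}y')h(y')/h(y)$ has law
\[
\PP^h_x=u(x)\PP^\eta_x+(1-u(x))\PP^{\eta'}_x ,
\]
and $u(X_j)$ is a bounded martingale for it. Let $L>\delta$ be a large constant, to be chosen below, and let $0\leq s<T-2L$. Since $t(X_j)$ tends to $\infty$ or to $T$, the exit time $\tau$ from $E_{s+2L}$ is finite. The exit matrix
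\[
M(x,y):=\PP^h_x(X_\tau=y),\qquad x\in E_{s+2L},\quad y\notin E_{s+2L},
\]
is stochastic, and $u(x)=\sum_yM(x,y)u(y)$. Let $\sigma$ be the geodesic ray from $0$ to $\eta$.

\medskip\noindent\emph{The rows indexed by $E_s$ have a common part.}
Put $w_0=\sigma(s+L)$. Choose $w\in\Gamma$ with $d(w,w_0)\leq C_0$, where $C_0$ is the diameter of $\Gamma\backslash\B$. For $L\geq C_0$ we have $w\in E_{s+2L}$. Let $\zeta\in\{\eta,\eta'\}$ and $x\in E_s$. By \eqref{hyp},
\[
(w_0|\zeta)\geq s+L-\delta,\qquad (x|w_0)\geq t(x)-\delta,\qquad (x|\zeta)\leq t(x)+\delta .
\]
So \eqref{base} gives $(x|\zeta)_w\leq3\delta+C_0$. By Lemma \ref{chain}(a) there is $R$, independent of $L$, such that under $\PP^\zeta_x$ the chain comes within distance $R$ of $w$ with probability at least $1/2$. From a point $y$ with $d(y,w)\le R$ it reaches $w$ with probability
\[
F(y,w)\,h_\zeta(w)/h_\zeta(y)\geq F(y,w)F(w,y).
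\]
The right side takes finitely many positive values. Hence the chain visits $w$ with probability at least $2c$, where $c\in(0,1/2]$ depends only on $\Gamma$ and $\mu$.

If $y\notin E_{s+2L}$, then \eqref{base} and \eqref{hyp} give $(y|\zeta)_{w_0}\geq(y|\zeta)-|w_0|\geq L-\delta$. By \eqref{poisson}, \eqref{green} and \eqref{twosided}, the probability of reaching $w$ from $y$ is at most
\[
G(y,w)\,h_\zeta(w)/h_\zeta(y)\leq Ce^{-2Q(y|\zeta)_w}\leq C'e^{-2QL}.
\]
Fix $L$ so that this is at most $c$. Then under $\PP^h_x$ the chain visits $w$ before time $\tau$ with probability at least $c$. By the strong Markov property,
\begin{equation}\label{doeblin}
M(x,\cdot)\geq c\,M(w,\cdot)\qquad\text{for all }x\in E_s .
\end{equation}

\medskip\noindent\emph{The rows have exponential tails.}
Put $s'=s+2L$. Suppose that $t(y)\leq s'$ and $t(y')>s'+l$, with $l\geq4\delta$. By \eqref{hyp}, $(y|y')\leq t(y)+\delta$ and $(y|\sigma(s'))\geq t(y)-\delta$. As $|y'|\geq t(y')$, it follows that
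\[
d(y,y')\geq|y|+s'+l-2t(y)-2\delta\geq d(y,\sigma(s'))+l-4\delta .
\]
Lemma \ref{chain}(b), applied to $\eta$ and to $\eta'$, now gives
\begin{equation}\label{tail}
M\big(x,\{t>s+2L+l\}\big)\leq Ce^{-\kappa l}\qquad(l\geq0).
\end{equation}

\medskip\noindent\emph{Iteration.}
Let $x,x'\in E_s$. Let $Y$ have law $(M(x,\cdot)-cM(w,\cdot))/(1-c)$, and let $Y'$ be an independent variable defined in the same way from $x'$. Put $Z=\max\{t(Y),t(Y')\}$. Then
\[
|u(x)-u(x')|=(1-c)\,\big|\EE\,(u(Y)-u(Y'))\big|\leq(1-c)\,\EE\,\osc(Z).
\]
By \eqref{tail}, $\EE\,e^{\alpha(Z-s)}\leq e^{2\alpha L}(1+C\alpha)$ for $0<\alpha\leq\kappa/2$. Fix $\alpha<1$ in this range so small that $(1-c)e^{2\alpha L}(1+C\alpha)\leq1-c/2$. The number
\[
A:=\sup_{s\geq0}\ \osc(s)\,e^{\alpha(T-s)}
\]
is finite, since $\osc\leq1$. We have shown that $\osc(s)e^{\alpha(T-s)}\leq(1-c/2)A$ for $s<T-2L$. For $s\geq T-2L$ the same quantity is at most $e^{2\alpha L}$. Hence $A\leq e^{2\alpha L}$.
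\end{proof}

\subsection{H\"older continuity of the density}

\begin{proof}[Proof of Theorem \ref{holder}]
Let $\eta,\eta'\in U$. By \eqref{D0}, the points $e$ and $y_k$ lie in $E_{D_0}$. At these points the quotient $h_\eta/h_{\eta'}=u/(1-u)$ lies between two positive constants, by \eqref{poisson}, \eqref{D0} and \eqref{twosided}. Proposition \ref{contraction} therefore bounds the absolute value of the logarithm of \eqref{ansatz} by
\[
Ce^{-\alpha T}\leq C\|\eta-\eta'\|^{\alpha/2}.
\]
The function $(\xi|\cdot)$ is Lipschitz on $U$, so $\log f$ agrees almost everywhere on $U$ with a H\"older function.

The same argument, applied to the two points $e,\gamma_0\in E_{|\gamma_0|}$, shows that
\[
\eta\mapsto\log\frac{h_\eta(\gamma_0)}{h_\eta(e)}
=\log P(\gamma_0,\eta)+\log f(\gamma_0^{-1}\eta)-\log f(\eta)
\]
has a H\"older version on $S$. Hence $\log f$ has a H\"older version on $\gamma_0U$ too. The open sets $U$ and $\gamma_0U$ cover $S$.
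\end{proof}

\subsection{Proof of the main theorem}

We need two further lemmas, both proved in Section \ref{lemmas}. For $0<\beta<1$, let $\HH_\beta$ be the space of holomorphic functions $g$ on $\B$ such that $e^{-\beta d(0,z)}g(z)\to0$ at the boundary, with the norm $\sup_ze^{-\beta d(0,z)}|g(z)|$. Such functions need not have boundary values.

\begin{lemma}\label{pairing}
Assume that $\nu$ has a $\beta$-H\"older density and that $\sum_\gamma\mu(\gamma)e^{\beta|\gamma|}<\infty$. Then there is a continuous linear form $\Lambda$ on $\HH_\beta$ with $\Lambda(1)=1$ and
\[
\Lambda(g)=\sum_\gamma\mu(\gamma)\,\Lambda(g\circ\gamma)\qquad(g\in\HH_\beta).
\]
\end{lemma}

\begin{lemma}\label{gauss}
For every discrete subgroup $\LL$ of $\C^q$ there is $\lambda>0$ with the following property. If $\sum_{z\in\LL}|a_z|e^{\lambda\|z\|^2}<\infty$ and $\sum_{z\in\LL}a_ze^{\omega\cdot z}=0$ for all $\omega\in\C^q$, then all the $a_z$ vanish.
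\end{lemma}

Here $\omega\cdot z=\sum_j\omega_jz_j$. For finite sums, the lemma is just the linear independence of exponentials.

Suppose now that (H1) or (H2) holds and that $\nu$ is not singular. Under (H2) put $\Gamma'=\Gamma$. In both cases Theorem \ref{holder} applies, so Lemma \ref{pairing} provides $\Lambda$ for some $\beta\in(0,1)$.

Let $\omega\in\Omega(\Gamma')$ with $\|\omega\|_\infty<\beta$. By \eqref{period}, $e^{\Phi_\omega}$ belongs to $\HH_\beta$, and it tends to $1$ in that space as $\omega\to0$. Define
\[
v_\omega(x):=\Lambda(e^{\Phi_\omega}\circ x),\qquad x\in\Gamma .
\]
By Lemma \ref{pairing} and \eqref{period}, for all sufficiently small $\omega$,
\begin{equation}\label{twisted}
v_\omega\text{ is harmonic},\qquad v_\omega(e)\neq0,\qquad
v_\omega(\gamma x)=e^{\pi_\omega(\gamma)}v_\omega(x)\quad(\gamma\in\Gamma').
\end{equation}

\head{Case (H2).}
Choose an integral form $\omega$ with $\|\omega\|_\infty<p$. Since $|\pi_\omega(\gamma)|\leq\|\omega\|_\infty|\gamma|$, the function
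\[
\psi(z):=\sum_\gamma\mu(\gamma)\,e^{z\pi_\omega(\gamma)}
\]
is holomorphic on a disc of radius greater than $1$ centred at $0\in\C$. By \eqref{twisted} applied to $z\omega$, it equals $1$ near $0$. Hence $\psi(1)=\psi(-1)=1$. Because $\omega$ is integral, $e^{\pm\pi_\omega}=e^{\pm\Rea\pi_\omega}$, and so
\[
\sum_\gamma\mu(\gamma)\cosh\big(\Rea\pi_\omega(\gamma)\big)=1 .
\]
Thus the homomorphism $\Rea\pi_\omega=\Ima\pi_{i\omega}$ vanishes on the support of $\mu$, and therefore on $\Gamma$. By \eqref{hodge}, $\omega=0$, a contradiction.

\head{Case (H1).}
Identify $\Omega(\Gamma')$ with $\C^q$, $q\geq1$, and write $\pi_\omega(\gamma)=\omega\cdot\Pi(\gamma)$. By \eqref{hodge}, the image $\LL$ of the homomorphism $\Pi:\Gamma'\to\C^q$ is a lattice. By \eqref{period}, $\|\Pi(\gamma)\|\leq C|\gamma|$ with $C$ independent of $\mu$.

Let $x_1=e,\dots,x_N$ represent the cosets in $\Gamma'\backslash\Gamma$. For a character $\chi:\LL\to\C^*$, define the $N\times N$ matrix
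\[
W(\chi)_{ij}:=\sum_{\gamma\in\Gamma'}\mu(x_i^{-1}\gamma x_j)\,\chi(\Pi(\gamma)).
\]
A function $v$ with $v(\gamma x)=\chi(\Pi(\gamma))v(x)$ for $\gamma\in\Gamma'$ is harmonic exactly when $W(\chi)$ fixes the vector $(v(x_i))_i$. Expanding the determinant gives
\[
\det(I-W(\chi))=\sum_{z\in\LL}a_z\,\chi(z),
\]
with coefficients independent of $\chi$. Let $\lambda$ be given by Lemma \ref{gauss}. Each term of the determinant is a product of $N$ entries, and $\|z_1+\dots+z_N\|^2\leq N\sum_i\|z_i\|^2$. So we can choose $K(\Gamma)$, in terms of $\Gamma$ and a fixed choice of $\Gamma'$, so that (H1) implies $\sum_z|a_z|e^{\lambda\|z\|^2}<\infty$.

By \eqref{twisted}, the entire function $\omega\mapsto\sum_za_ze^{\omega\cdot z}$ vanishes near $0$, hence on $\C^q$. By Lemma \ref{gauss} all the $a_z$ are zero. Thus $I-W(\chi)$ is singular for \emph{every} character $\chi$.

Take $\chi$ unitary and non-trivial. We obtain a non-zero harmonic function $v$ with $v(\gamma x)=\chi(\Pi(\gamma))v(x)$. Its modulus takes finitely many values, so it attains its maximum at some $x$. By strict convexity of the disc, $v(x\gamma)=v(x)$ for all $\gamma$ in the support of $\mu$. By non-degeneracy $v$ is constant, which contradicts $\chi\neq1$. This completes the proof. \qed

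\section{Examples and a counterexample}\label{examples}

\subsection{Arithmetic lattices of the first kind}

Let $k\neq\mathbb Q$ be a totally real number field and $k'$ a totally imaginary quadratic extension. Take a Hermitian form in $n+1$ variables over $k'$ that has signature $(n,1)$ at one real place of $k$ and is definite at the others. The integral points of its special unitary group give a cocompact lattice in $\PU(n,1)$. For instance, one may take
\[
k=\mathbb Q(\sqrt2),\qquad k'=k(i),\qquad
z_1\bar z_1+\dots+z_n\bar z_n-\sqrt2\,z_0\bar z_0 .
\]
Kazhdan \cite{Kz} proved that these lattices have congruence subgroups with $b_1>0$; see also \cite[Ch.~VIII]{BW}. By (H1), the singularity conjecture holds for every lattice commensurable with one of them.

Arithmeticity plays no role in our proof. The theorem applies equally to any compact ball quotient that has a finite cover mapping holomorphically onto a curve of positive genus.

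\subsection{Surface groups}

For $n=1$, every cocompact lattice has a closed surface group as a subgroup of finite index. So (H1) gives another proof of the singularity conjecture for cocompact Fuchsian groups \cite{Be,KT}. For the surface groups themselves (H2) applies. In particular, every non-degenerate law with exponential moments of all orders has a singular hitting measure.

\subsection{A small exponential moment is not enough}

Every cocompact lattice carries a non-degenerate $\mu$ with an exponential moment and with $\nu=m$. This is a form of the classical discretization \cite{Fu,LS}, which we recall.

Take $R\geq C_0$ such that $\{|\gamma|\leq R-1\}$ generates $\Gamma$. Let $b$ be normalized volume on the ball of radius $1$ about $0$. Consider the chain $(Z_j)$ in $\B$ with initial law $b$ that jumps from $z$ to a uniform point of the ball of radius $R+1$ about $z$. For a constant $\epsilon>0$, this jump law dominates $\epsilon\,\gamma b$ whenever $d(z,\gamma0)\leq R$.

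We may therefore perform each jump by first tossing a coin with success probability $\epsilon$. On success we choose such a $\gamma$ uniformly and draw the next point from $\gamma b$. On failure we use the residual law. Let $J$ be the time of the first success, and let $\mu$ be the law of the element $\gamma$ chosen then.

The measure $\mu$ charges every $\gamma$ with $|\gamma|\leq R-1$. It has an exponential moment, since $J$ is geometric and $|\gamma|\leq(R+1)J$. For $\varphi\in C(S)$, the Poisson integral $\tilde\varphi$ is bounded and has the mean value property on balls. Optional stopping gives
\[
\int\varphi\,dm=\EE\,\tilde\varphi(Z_0)=\EE\,\tilde\varphi(Z_J)
=\sum_\gamma\mu(\gamma)\int\varphi\,d(\gamma m),
\]
so $\nu=m$.

Consequently, if $b_1(\Gamma)>0$, the supremum of the orders of exponential moments attained by non-degenerate walks with an absolutely continuous hitting measure is \emph{positive and finite}. Hypothesis (H2) is optimal up to the value of $p(\Gamma)$.

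\section{Concluding remarks and open questions}\label{open}

\noindent{\bf Related work on the conjecture.}
The closest results are \cite{Be,KT,Bog}. Kosenko and Tiozzo compare the Na\"im current of the walk with the Liouville current. For Kleinian groups, Bogachev uses quasi-Fuchsian surface subgroups, whose limit sets separate the sphere. By the work of Delzant and Gromov \cite{DG}, cocompact lattices of $\PU(n,1)$ with $n\geq2$ have no convex cocompact subgroups of this separating type. Holomorphic functions were previously applied to stationary measures on the circle by Kosenko \cite{Ko}, through Cauchy transforms.

\head{Related work on regularity.}
The use of positive matrix products for Martin kernels goes back to Derriennic \cite{De} on free groups. For hyperbolic groups, Martin kernels are controlled by Ancona's inequalities \cite{An}, which Gou\"ezel \cite{Go} extended to laws with exponential moments of all orders. For such laws the two-sided bound \eqref{twosided} is known \cite{BHM,GT,KZ1}. An exponential tail does not in general give Ancona's inequalities \cite{Go}, so our proof of Theorem \ref{holder} draws its estimates from absolute continuity instead. Magnifying at a Lebesgue point is a classical device in rigidity theory. Unlike the matrices of \cite{CU}, ours are infinite and need not be positive, so Birkhoff's coefficient is replaced by \eqref{doeblin} and \eqref{tail}. The iteration that absorbs long jumps is of the type used by Bass and Levin \cite{BL}.

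\head{Characters.}
Twisting by characters is the standard way of studying abelian covers. In that language, the proof under (H1) exploits a familiar contrast: the Fermi variety of a periodic operator of finite range is algebraic, while that of a differential operator is in general only analytic \cite{Ku}. For the Laplacian of a K\"ahler manifold it contains the characters $e^{\pi_\omega}$, which are Zariski dense among the characters of $\LL$.

\head{Dimension drop.}
For finitely supported walks, singularity is equivalent to the strict inequality $\mathrm{entropy}<Q\times\mathrm{drift}$ \cite{BHM,GT}. The Hausdorff dimension of $\nu$ in the metric $e^{-(\eta|\eta')}$ is the ratio of entropy to drift \cite{Ta}. For finitely supported walks on the lattices in (H1), this dimension is thus strictly less than $2n$.

\head{The remaining lattices.}
Some arithmetic lattices of $\PU(n,1)$ built from division algebras have $b_1=0$ on all congruence covers \cite{Cl}. To our knowledge it is open whether they have other finite covers with $b_1>0$. Theorem \ref{holder} applies to them, but we have no characters with which to test the density. Lattices in $\mathrm{Sp}(n,1)$, $n\geq2$, have property (T), so they also require another argument.

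\head{The critical moment.}
Can the Gaussian moment in (H1) be replaced by an exponential one, for instance for triangle groups? For a closed surface, what is the supremum considered at the end of Section \ref{examples}?

\section{Proof of some lemmas}\label{lemmas}

\noindent{\bf Proof of Lemma \ref{blowup}.}
Let $\ell=\sum_\gamma\mu(\gamma)|\gamma|$ and fix $D$ as in \eqref{shadow}; that inequality uses only the absence of atoms. Call $x$ \emph{good} if $G(e,x)\geq\varepsilon_0e^{-Q|x|}$, where $\varepsilon_0>0$ is chosen below.

For $1\leq j\leq N$, Markov's inequality gives $\PP(|X_j|>4\ell N)\leq1/4$. The Markov property and \eqref{shadow} give $\PP(X_\infty\notin O_D(X_j))\leq1/4$. Also
\[
\sum_{j=1}^N\PP\big(X_j\text{ is not good},\ |X_j|\leq4\ell N\big)
\leq\varepsilon_0\sum_{|x|\leq4\ell N}e^{-Q|x|}\leq C\varepsilon_0N .
\]
Take $\varepsilon_0$ with $C\varepsilon_0\leq1/4$. Then the events $\{X_j\text{ is good and }X_\infty\in O_D(X_j)\}$, $j\le N$, have average probability at least $1/4$ for every $N$. By Fatou's lemma, infinitely many of them occur with probability at least $1/4$. Almost surely $X_\infty$ is a Lebesgue point of $f$ at which $0<f<\infty$.

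We thus find such a point $\eta_0$, and good elements $x_k$ with $|x_k|\to\infty$ and $\eta_0\in O_D(x_k)$. Put $a=f(\eta_0)$ and $y_k=x_k^{-1}$, and pass to a subsequence with $y_k\to\xi\in S$. Since $F(y_k,e)=F(e,x_k)$, the first assertion holds.

Let $V\subset S\setminus\{\xi\}$ be compact. There is $D'\geq D$ such that $(y_k|\eta)\leq D'$ on $V$ for large $k$, that is, $x_kV\subset O_{D'}(x_k)$. By \eqref{hyp}, this shadow is contained in $B_k:=\{\eta:(\eta_0|\eta)\geq|x_k|-D'-\delta\}$. As $P(x_k,\cdot)\leq e^{Q|x_k|}$,
\[
\int_V|f(x_k\eta)-a|\,dm(\eta)\leq e^{Q|x_k|}\int_{B_k}|f-a|\,dm .
\]
The right side tends to $0$, because $m(B_k)\leq C_{D'}e^{-Q|x_k|}$ and $\eta_0$ is a Lebesgue point. So $f\circ x_k\to a$ in measure, and almost everywhere along a subsequence. \qed

\head{Proof of Lemma \ref{chain}.}
In this proof put $t(y)=(y|\eta)_x$ and $\rho(y)=(x|\eta)_y=d(x,y)-t(y)$, and let $\sigma$ be the ray from $x$ to $\eta$. The function $t$ is non-negative and $1$-Lipschitz. By \eqref{hyp}, $(y|\sigma(t(y)))_x\geq t(y)-\delta$, which means that
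\begin{equation}\label{foot}
d\big(y,\sigma(t(y))\big)\leq\rho(y)+2\delta .
\end{equation}
So at most $Ce^{Qr}$ elements of $\Gamma$ have $\rho\leq r$ and $t$ in a given interval of length $1$. Since $\kappa<Q$, for every interval $I$ we get
\begin{equation}\label{slab}
\sum_{y\in\Gamma:\ t(y)\in I}e^{-(2Q-\kappa)\rho(y)}\leq C(1+\operatorname{length}I).
\end{equation}
By \eqref{poisson}, \eqref{green} and the upper bound on $f$, the expected number of steps from $y$ to $y\gamma$ under $\PP^\eta_x$ is
\begin{equation}\label{steps}
\frac{G(x,y)\,\mu(\gamma)\,h_\eta(y\gamma)}{h_\eta(x)}
\leq\frac{C\,\mu(\gamma)\,e^{Q|\gamma|}\,e^{-2Q\rho(y)}}{f(x^{-1}\eta)} .
\end{equation}

(a) We have $t(X_0)=0$ and $t(X_j)\to\infty$. So some step $y\to y\gamma$ has $t(y)\leq t(w)<t(y\gamma)$, and for it $|t(y)-t(w)|\leq|\gamma|$. Applying \eqref{foot} to $y$ and $w$ gives
\[
d(y,w)\leq\rho(y)+|\gamma|+D+4\delta .
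\]
On the event in (a), this step therefore satisfies $e^{\kappa(\rho(y)+|\gamma|+D+4\delta-R)}\geq1$. Multiply \eqref{steps} by this factor and sum over all $(y,\gamma)$ with $|t(y)-t(w)|\leq|\gamma|$. By \eqref{slab}, the probability is at most
\[
\frac{C_D\,e^{-\kappa R}}{f(x^{-1}\eta)}\sum_\gamma\mu(\gamma)(1+|\gamma|)e^{(Q+\kappa)|\gamma|}.
\]
The series converges because $Q+\kappa<p$.

(b) We have $\sum_{|\gamma|\geq r}\mu(\gamma)e^{Q|\gamma|}\leq Ce^{-\kappa r}$ and $d(y,w)\geq|t(y)-t(w)|$. By \eqref{steps}, the probability is at most
\[
\frac{C\,e^{-\kappa l}}{f(x^{-1}\eta)}\sum_{y}e^{-2Q\rho(y)}e^{-\kappa|t(y)-t(w)|}.
\]
By \eqref{slab} on unit intervals, the last sum is bounded uniformly in $x$, $w$ and $\eta$. \qed

\head{Proof of Lemma \ref{pairing}.}
We use the classical duality between growth of holomorphic functions and H\"older continuity. Let $g$ be holomorphic near the closed ball, and put $\Lambda(g)=\int gf\,dm$. Fix $\zeta\in S$. Let $g_r(\theta)=g(re^{i\theta}\zeta)$, and let $f_r$ be the Poisson integral at radius $r$ of the function $\theta\mapsto f(e^{i\theta}\zeta)$. The Hardy--Littlewood estimate for H\"older functions and the definition of the norm give, uniformly in $\zeta$,
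\[
|\partial_rf_r|\leq C(1-r)^{\beta-1},\qquad
|g_r|\leq C\|g\|_{\HH_\beta}(1-r)^{-\beta/2}.
\]
Expansion in Fourier series shows that
$\frac{d}{dr}\int g_rf_r\,d\theta=2\int g_r\,\partial_rf_r\,d\theta$.
Since $(1-r)^{\beta/2-1}$ is integrable on $(0,1)$, we obtain
\[
\Big|\int g(e^{i\theta}\zeta)f(e^{i\theta}\zeta)\,d\theta\Big|\leq C\|g\|_{\HH_\beta}.
\]
Averaging over $\zeta$ gives $|\Lambda(g)|\leq C\|g\|_{\HH_\beta}$.

For every $g\in\HH_\beta$, the dilates $g(r\,\cdot)$ converge to $g$ in $\HH_\beta$ as $r\to1$. Indeed, they converge on compact sets, and near the boundary they are controlled by the maximum principle. So $\Lambda$ extends continuously to $\HH_\beta$.

If $g$ is holomorphic near the closed ball, so is $g\circ\gamma$, and the identity to be proved is the stationarity of $\nu$. Both of its sides are continuous in $g$, because $\|g\circ\gamma\|_{\HH_\beta}\leq e^{\beta|\gamma|}\|g\|_{\HH_\beta}$. Hence it holds on all of $\HH_\beta$. \qed

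\head{Proof of Lemma \ref{gauss}.}
Choose $\lambda$ with $\sum_{z\in\LL\setminus\{0\}}e^{-\lambda\|z\|^2}<1$. Equip $\C^q$ with the complex Gaussian probability measure for which
\[
\EE\big(e^{\omega\cdot z}\,\overline{e^{\omega\cdot z'}}\big)=e^{2\lambda\langle z,z'\rangle}.
\]
The functions $\phi_z(\omega)=e^{\omega\cdot z-\lambda\|z\|^2}$ are unit vectors in $L^2$, and $|\langle\phi_z,\phi_{z'}\rangle|=e^{-\lambda\|z-z'\|^2}$. The coefficients $b_z=a_ze^{\lambda\|z\|^2}$ are summable, and $\sum_zb_z\phi_z=0$ in $L^2$. Let $z_0$ maximize $|b_z|$. Taking the scalar product with $\phi_{z_0}$ gives
\[
|b_{z_0}|\leq|b_{z_0}|\sum_{z\neq z_0}e^{-\lambda\|z-z_0\|^2}.
\]
Hence $b_{z_0}=0$, and all the coefficients vanish. \qed

\end{document}
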